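# Polynomial cost of fast controls for nonlinear Schrödinger equations on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schrödinger equation with nonlinearity $\pm|u|^{2p}u$ on $\mathbb T^d$, $(d,p)\ne(1,1)$, controlled from an arbitrary open set. For the linear equation, control in time $T$ from a non-dense open set costs at least $e^{c/T}$. We prove that the nonlinearity removes this exponential barrier. Any two states of size $R$ in $H^s$ can be joined exactly, in any time $T$ and from any ball of radius $r$, by a control whose $H^s$ norm is polynomial in $R$, $1/T$ and $1/r$. The range of $s$ includes the energy space whenever the equation is energy-subcritical. For smoother states we determine the exact order of the cost in the Wiener algebra: it is $R+(R/T)^{1/(2p+1)}$. Finally, we show that this law fails for the integrable equation $d=p=1$.

## 1. Introduction

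### 1.1. Control of Schrödinger equations and its cost

Let $d,p\ge1$ be integers, $\lambda=\pm1$, and let $\omega$ be a nonempty open subset of $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. We consider

$$
i\partial_tu=-\Delta u+\lambda|u|^{2p}u+h\quad\text{in }(0,T)\times\mathbb T^d,\qquad u(0)=u_0. \tag{1.1}
$$

A *control* is a function $h$ supported in $\omega$. It *steers* $u_0$ to $u_1$ if the solution exists on $[0,T]$ and $u(T)=u_1$. The *cost* is the least norm of such a control.

The linear equation ($\lambda=0$) is exactly controllable from every $\omega$ in every time [Jaf90a, KL05, AM14]. Its fast controls are, however, very expensive. Miller [Mil04] proved that the cost over the unit ball of $L^2$ is at least $e^{c/T}$ as $T\to0$ when $\overline\omega\neq\mathbb T^d$. See [TT07, Lis14] for related bounds. Smoothness of the data does not restore a polynomial cost. Indeed, if $h$ steers $u_0$ to $0$ and $\psi\in C_c^\infty(\mathbb T^d\setminus\overline\omega)$, Taylor's formula in time gives

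$$
|\langle u_0,\psi\rangle|\le\int_0^T\|h\|_{L^2}\|e^{it\Delta}\psi\|_{L^2(\omega)}\,dt\le C_MT^M\|h\|_{L^1L^2}\qquad\text{for all }M.
$$

For the nonlinear equation, local controllability is obtained by perturbation of the linear theory, see [RZ10]. Large data were first treated by combining it with stabilization [DGL06, Lau10a, Lau10b, Loy25]. The control time then depends on the data. Le Balc'h and Martin [LM23] considered the defocusing cubic equation for $d\le3$, with $\omega$ containing a neighborhood of the faces of the fundamental cube. They proved that data of energy at most $R$ can be steered to zero in time $C\log(R+1)$. They asked whether the time can be made arbitrarily small and whether the assumption on $\omega$ can be weakened. Recently, Niu and Xiang [NX26] proved small-time global exact controllability in $L^2$ for the cubic equation on the circle. Their theorem gives no bound on the control.

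Any proof that ends with local controllability near zero has to pay for the linear constant $e^{c/T}$. The question addressed here is whether this price is intrinsic.

### 1.2. Main results

Set

$$
m=2p+1,\qquad s_*=\frac d2-\min\Big(\frac1p,\frac d{d+2}\Big).
$$

**Theorem 1.1.** *Let $(d,p)\ne(1,1)$ and $s>s_*$. There is $N=N(d,p,s)$ with the following property. Suppose that $\omega$ contains a ball of radius $r\le1$. Let $T>0$, and let $u_0,u_1\in H^s(\mathbb T^d)$ have norm at most $R$. Then some control steers $u_0$ to $u_1$ in time $T$, with $u\in C([0,T];H^s)\cap L^{2p}(0,T;L^\infty)$ and*

$$
\|h\|_{L^\infty(0,T;H^s)}+\|u\|_{L^\infty(0,T;H^s)}\le\Big(2+R+\frac1T+\frac1r\Big)^N .
$$

The second result gives the exact order of the cost. Let $\mathcal A$ be the Wiener algebra, with norm $\|u\|_{\mathcal A}=\sum_k|\hat u(k)|\geq\|u\|_{L^\infty}$.

**Theorem 1.2.** *Let $(d,p)\ne(1,1)$ and $\sigma>d(2p+\frac12)$.*

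*(i) There is $C=C(d,p,\sigma,\omega)$ such that, if $0<T\le1$ and $u_0,u_1\in H^\sigma$ have norm at most $R$, some control $h\in L^\infty(0,T;H^\sigma)$ steers $u_0$ to $u_1$ with*

$$
\|h\|_{L^1(0,T;\mathcal A)}+\|u\|_{L^\infty((0,T)\times\mathbb T^d)}\le C\big(R+(R/T)^{1/m}\big).
$$

*If $TR^{2p}\le1$, then also $\|h\|_{L^\infty(0,T;\mathcal A)}\le CT^{-1}(R/T)^{1/m}$.*

*(ii) Suppose that $\phi\in\mathcal A$ does not vanish identically outside $\overline\omega$. There is $c>0$ such that, for $0<T\le1$ and $R\ge T$, every control $h\in L^1(0,T;\mathcal A)$ steering $R\phi$ to $0$ with $u\in C([0,T];\mathcal A)$ satisfies*

$$
\min\big(\|h\|_{L^1(0,T;\mathcal A)},\ \|u\|_{L^\infty((0,T)\times\mathbb T^d)}\big)\ge c\big(R+(R/T)^{1/m}\big).
$$

The excluded case is a true exception to this law, which would give $T^{-1/3}$.

**Theorem 1.3.** *Let $d=p=1$, and suppose that $\phi\in H^3(\mathbb T)$ does not vanish identically outside $\overline\omega$. There is $c>0$ such that, for $0<T\le1$, every control $h\in L^1(0,T;H^3)$ steering $\phi$ to $0$ satisfies*

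$$
\|u\|_{L^\infty((0,T)\times\mathbb T)}\ge cT^{-1},\qquad\|h\|_{L^1(0,T;\mathcal A)}\ge cT^{-1/2}.
$$

**Comments.** Theorem 1.1 covers both signs of the nonlinearity and every $s>d/2$, including energy-supercritical equations. It covers $H^1$ for $d\le2$ and for the cubic equation on $\mathbb T^3$. In particular, for $d=2,3$ the control time of [LM23] can be taken arbitrarily small, from any open set. The main point, however, is the estimate. We know of no earlier polynomial bound on the cost for (1.1). By Theorem 1.2(ii), the cost in $H^s$, $s>d/2$, is also bounded below by a power of $1/T$.

For the cubic equation with $d\ge2$ and fixed smooth data, Theorem 1.2 gives $\|h\|_{L^2((0,T)\times\omega)}\le CT^{-5/6}$. For fixed $T$ and large smooth data, the cost in $L^1\mathcal A$ is linear in the size of the data.

The proof has two main ingredients. First, fast waves are cheap to emit from $\omega$, and a resonant family of $m$ such waves of amplitude $Z$ creates any prescribed Fourier mode at rate $Z^m$. This gives approximate controllability and explains the exponent $1/m$. Second, we use this mechanism to create short pulses that act as diffraction gratings. They couple all the slow or trapped modes, however high their frequency, to modes that cross $\omega$ quickly. The equation linearized along these pulses is exactly controllable at polynomial cost.

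Several ideas come from earlier work. Linearizing around a trajectory that starts and ends at zero is Coron's return method [Cor07]. High-frequency waves emitted from $\omega$ are used in [NX26], where they act through a phase-induced transport. The creation of modes by resonance, and its analysis in the Wiener algebra, appear in Carles, Dumas and Sparber [CDS10]. Sarychev [Sar12] used resonant interactions for approximate control by finitely many Fourier modes. The partition in Lemma 4.1 is modeled on the resonance blocks of Nekhoroshev theory. Theorem 1.3 uses the Lax pair of Zakharov and Shabat [ZS72].

**Extensions.** Any real $\lambda\neq0$ is covered by rescaling $u$. Theorem 1.2 also determines the minimal time under a constraint. For $\phi\in H^\sigma$ as in (ii), the least time needed to reach $0$ with $\|h\|_{L^1\mathcal A}\le B$ is comparable to $B^{-m}$ as $B\to\infty$.

**Open questions.** We prove no upper bound when $d=p=1$. The controls of Theorems 1.1 and 1.2 are different, and the optimal exponents in $L^2$ and $H^s$ are not determined. Our method also uses the arithmetic of $\mathbb Z^d$, so other manifolds are not covered.

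### 1.3. Organization of the paper

Section 2 contains the functional setting and a linear estimate. Section 3 proves approximate controllability. Section 4 constructs the reference trajectory and controls the linearized equation. The three theorems are proved in Section 5.

## 2. Well-posedness results and linear estimates

We write $F(u)=\lambda|u|^{2p}u$, $e_k=e^{ik\cdot x}$, $S(t)=e^{it\Delta}$, $E_k=S(t)e_k$, and

$$
\|u\|_{H^s}^2=\sum_k\langle k\rangle^{2s}|\hat u(k)|^2,\qquad\mathcal Dg(t)=-i\int_0^tS(t-t')g(t')\,dt'.
$$

Equation (1.1) means $u=S(t)u_0+\mathcal D(F(u)+h)$. By Gronwall's lemma, solutions are unique in $C([0,T];L^2)\cap L^{2p}(0,T;L^\infty)$. In Sections 2–4 and 5.1, constants depend only on $d$, $p$ and the regularity exponents.

### 2.1. The Wiener algebra

The group $S(t)$ is isometric on $\mathcal A$. For $s\ge0$,

$$
\|uv\|_{H^s}\le C\big(\|u\|_{L^\infty}\|v\|_{H^s}+\|u\|_{H^s}\|v\|_{L^\infty}\big). \tag{2.1}
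$$

Hence a solution in $C([0,\tau];\mathcal A)$ keeps the regularity of its data, and

$$
\|u\|_{L^\infty H^s}\le\exp\big(C\tau\|u\|_{L^\infty\mathcal A}^{2p}\big)\big(\|u_0\|_{H^s}+\|h\|_{L^1H^s}\big). \tag{2.2}
$$

The contraction principle in $C([0,\tau];\mathcal A)$ gives the following lemma.

**Lemma 2.1.** *There is $c_0>0$ such that, if $U,y\in C([0,\tau];\mathcal A)$ and $\kappa:=\tau(\|U\|_{L^\infty\mathcal A}+\|y\|_{L^\infty\mathcal A})^{2p}\le c_0$, then the equation*

$$
v=y+\mathcal D\big(F(U+v)-F(U)\big)
$$

*has a solution with $\|v-y\|_{L^\infty\mathcal A}\le C\kappa\|y\|_{L^\infty\mathcal A}\le\|y\|_{L^\infty\mathcal A}$.*

### 2.2. Some properties of the spaces $X$ and $Y$

Let $s>s_*$ and $T\le1$. Fix $\gamma>\max(2p,2(d+2)/d)$ such that $s>d/2-2/\gamma$, and put $\vartheta=\frac1{2p}-\frac1\gamma>0$. Bourgain and Demeter [BD15, Theorem 2.4] proved that

$$
\|S(t)f\|_{L^\gamma((0,1)\times\mathbb T^d)}\le C_\epsilon\Lambda^{\frac d2-\frac{d+2}\gamma+\epsilon}\|f\|_{L^2}
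$$

for every $\epsilon>0$, if $f$ has spectrum in $\{|k|\le\Lambda\}$. Bernstein's inequality and dyadic summation give

$$
\|S(t)f\|_{L^\gamma(0,1;L^\infty)}\le C\|f\|_{H^s}. \tag{2.3}
$$

We need equivalent norms for which multiplication by a fast wave is harmless. For $0<\delta\le1$, let $\varpi(n)=1+\delta\langle n\rangle^s$ and define

$$
\|g\|_{\mathcal B}=\sum_n\varpi(n)|\hat g(n)|,\qquad\|f\|_X=\inf\sum_n\varpi(n)\|f_n\|_{H^s},
$$

$$
\|v\|_Y=\inf\sum_n\varpi(n)\big(\|v_n\|_{L^\infty(0,T;H^s)}+\|v_n\|_{L^\gamma(0,T;L^\infty)}\big).
$$

The infima are over all decompositions $f=\sum_{n\in\mathbb Z^d}e_nf_n$ and $v=\sum_{n\in\mathbb Z^d} e_nv_n$.

**Lemma 2.2.** *The following hold with constants independent of $\delta$ and $T$.*

*(a) $c\delta\|f\|_{H^s}\le\|f\|_X\le2\|f\|_{H^s}$, and the norm of $Y$ compares in the same way with that of $L^\infty H^s\cap L^\gamma L^\infty$. Moreover $\|f\|_X\le\|f\|_{\mathcal B}$ and $\|v\|_{L^\infty X}\le\|v\|_Y$.*

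*(b) Conjugation is isometric on $X$, and a Fourier multiplier $M(D)$ has norm at most $\sup|M|$. Also $\|gf\|_X\le C\|g\|_{\mathcal B}\|f\|_X$ and $\|gg'\|_{\mathcal B}\le C\|g\|_{\mathcal B}\|g'\|_{\mathcal B}$.*

*(c) $\|S(t)f\|_Y\le C\|f\|_X$ and $\|\mathcal Dg\|_Y\le C\|g\|_{L^1X}$.*

*(d) If $a+b=2p$, then, with any of the factors possibly conjugated,*

$$
\|U_1\cdots U_a\,v_0\cdots v_b\|_{L^1X}\le CT^{b\vartheta}\prod_{i=1}^a\|U_i\|_{L^{2p}\mathcal B}\prod_{i=0}^b\|v_i\|_Y .
$$

*Proof.* Part (a) follows from $\|e_nf\|_{H^s}\le C\langle n\rangle^s\|f\|_{H^s}$ and the obvious decompositions. Part (b) follows from $M(D)(e_nf)=e_nM(D+n)f$ and $\varpi(n+n')\le C\varpi(n)\varpi(n')$.

For (c), use (2.3) and the Galilean identity

$$
S(t)(e_nf)=e_n\,e^{-i|n|^2t}\,(S(t)f)(\cdot-2nt).
$$

For $\mathcal Dg$, it suffices by density to treat step functions $g$. These can be written $g=\sum e_ng_n$ with $\sum\varpi(n)\|g_n\|_{L^1H^s}\le2\|g\|_{L^1X}$, and Minkowski's inequality applies to each term.

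For (d), decompose each $v_i$ and apply (b) and (2.1). In every resulting term, one factor is estimated in $L^\infty H^s$ and $b$ factors in $L^{2p}L^\infty$. Hölder's inequality in time concludes. ∎

### 2.3. Emission of fast waves

Rescaling a fixed bump function, choose $\chi\ge0$ smooth and supported in a ball of radius $r\le1$ contained in $\omega$, with $\hat\chi(0)=1$ and

$$
\sum_{|n|\ge H}\langle n\rangle^s|\hat\chi(n)|\le C_{M,s}\,r^{-d-s}(1+rH)^{-M}\qquad(H,M,s\ge0). \tag{2.4}
$$

Define the set of *fast frequencies*

$$
\mathcal G(H,K)=\{l\in\mathbb Z^d:\ |l\cdot n|\ge K\text{ for all }n\in\mathbb Z^d\text{ with }0<|n|\le H\}.
$$

For $c\in C^1([0,\tau])$, let $\|c\|_*=\sup|c|+\int_0^\tau|c'|$. This norm is submultiplicative, and an integration by parts gives

$$
\Big|\int_0^tc(t')e^{i\Omega t'}dt'\Big|\le\frac{2\|c\|_*}{|\Omega|}. \tag{2.5}
$$

The next lemma says that on fast frequencies the localized force $\chi g$ acts like the distributed force $g$.

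**Lemma 2.3.** *Let $K\ge H^2\ge1$ and $|\Omega|\le K/2$. If $y$ has spectrum in $\mathcal G(H,K)$, then*

$$
\big\|\mathcal D\big((\chi-1)c(t)e^{-i\Omega t}S(t)y\big)\big\|_{L^\infty(0,\tau;X)}\le C_M\,\tau\,r^{-d-s}\Big(\frac1{K\tau}+\frac1{(rH)^M}\Big)\|c\|_*\|y\|_X .
$$

*The same holds with $\mathcal A$ in place of $X$ and $s=0$.*

*Proof.* The function equals $-iS(t)\sum_{n\ne0}\hat\chi(n)e_nM_n(D)y$, where

$$
M_n(l)=\int_0^tc(t')e^{it'(2l\cdot n+|n|^2-\Omega)}dt'.
$$

For $l\in\mathcal G(H,K)$ and $0<|n|\le H$, we have $|2l\cdot n+|n|^2-\Omega|\ge K/2$. Thus $|M_n(l)|\le4\|c\|_*/K$ by (2.5). For $|n|>H$, use $|M_n|\le\tau\|c\|_*$. Lemma 2.2(b) and (2.4) conclude. ∎

## 3. Approximate control by resonant interactions

In Sections 3 and 4 we assume $(d,p)\ne(1,1)$, that is, $pd\ge2$.

### 3.1. Definition of the frequencies and main properties

Let $\iota=(\iota_j)_{1\le j\le m}$, with $\iota_j=(-1)^{j-1}$. We will use that a nonzero polynomial of degree at most $D$ cannot vanish at all points with coordinates in $\{0,\dots,D\}$.

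**Lemma 3.1.** *Let $\Lambda,H\ge1$. There are vectors $q_{k,j}\in\mathbb Z^d$, indexed by $|k|\le\Lambda$ and $1\le j\le m$, of length at most $C(\Lambda H)^C$, such that:*

*(i) $\sum_j\iota_jq_{k,j}=0$ and $\sum_j\iota_j|q_{k,j}|^2=0$ for every $k$;*

*(ii) if $\nu_{k,j}$ are integers with $\sum|\nu_{k,j}|\le m$, and $(\nu_{k,j})_j\notin\mathbb Z\iota$ for some $k$, then*

$$
\Big(\sum_{k,j}\nu_{k,j}q_{k,j}\Big)\cdot n\ne0\qquad\text{for all }n\in\mathbb Z^d\text{ with }0<|n|\le H .
$$

*Proof.* For $a,b\in(\mathbb R^d)^p$, put $a_0=a_1+\dots+a_p$ and

$$
q_{2i-1}=b_i-a_0+a_i,\qquad q_{2i}=b_i-a_0-a_i,\qquad q_m=-2a_0 .
$$

This is a linear bijection from $\mathbb R^{2pd}$ onto $\Sigma=\{q:\sum\iota_jq_j=0\}$, and $\sum\iota_j|q_j|^2=4\,a\cdot b$. Take $b=|a|^2y-(a\cdot y)a$ with $y\in\mathbb R^{pd}$. Then $a\cdot b=0$. Since $pd\ge2$, the pairs $(a,b)$ obtained in this way span $\mathbb R^{2pd}$.

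Use independent variables $(a,y)$ for each $k$, so that (i) holds identically. For $n\ne0$, the form $q\mapsto(\sum\nu_jq_j)\cdot n$ vanishes on $\Sigma$ only if $\nu$ is proportional to $\iota$. Each expression in (ii) is therefore a nonzero polynomial of degree at most $3$ in these variables. There are at most $C\Lambda^{dm}H^d$ such expressions. Choose an integer point, with coordinates at most $C\Lambda^{dm}H^d$, at which their product is nonzero. ∎

### 3.2. The approximate controllability result

**Proposition 3.2.** *Let $\sigma>d(2p+\frac12)$. There are $c_1,C,N>0$ with the following property. Let $u_0,u_1\in H^\sigma$ have norm at most $R$. Assume*

$$
0<\tau\le1,\qquad\tau R^{2p}\le c_1,\qquad0<\eta\le\min(1,R),
$$

*and put $Z=(R/\tau)^{1/m}$. Then there is a control on $[0,\tau]$ whose solution satisfies*

$$
\|u(\tau)-u_1\|_{\mathcal A}\le\eta,\qquad\|u\|_{L^\infty\mathcal A}\le CZ,\qquad\|h\|_{L^\infty\mathcal A}\le Cr^{-d}Z/\tau, \tag{3.1}
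$$

$$
\|u\|_{L^\infty H^\sigma}+\|h\|_{L^\infty H^\sigma}\le\Big(\frac2{\tau\eta r}\Big)^N. \tag{3.2}
$$

*Proof.* We take $c_1\le1$. Then

$$
R\le Z\le1/\tau,\qquad\tau Z^m=R,\qquad\tau Z^{2p}=(\tau R^{2p})^{1/m}\le c_1^{1/m}.
$$

Let $\Lambda,H,Q$ be positive integers, to be chosen in Step 4, with $K:=Q/2\ge\max(H^2,m\Lambda H)$. Let $\Pi$ be the projection on the frequencies $|k|\le\Lambda$. Fix $\theta\in C_c^\infty(0,1)$ with $\theta\ge0$ and $\int\theta^m=1$, and write $\theta_\tau(t)=\theta(t/\tau)$.

*Step 1: Expansion of the nonlinearity.* Let $\phi=\Pi\phi$ with $\|\phi\|_{H^\sigma}\le3R$. Define $z_k\in\mathbb C$, depending continuously on $\phi$, by

$$
\lambda\,(p+1)!\,p!\,|z_k|^{2p}z_k=\frac i\tau\hat\phi(k).
$$

Since $2\sigma/(2m-1)>d$, Hölder's inequality gives $\sum|\hat\phi(k)|^{1/m}\le C\|\phi\|_{H^\sigma}^{1/m}$. Hence $\sum|z_k|\le CZ$. With the vectors of Lemma 3.1, set

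$$
w=\theta_\tau\sum_{|k|\le\Lambda}\sum_{j=1}^mz_kE_{k+Qq_{k,j}} .
$$

Expand $F(v+w)=\lambda(v+w)^{p+1}(\bar v+\bar w)^p$ into monomials in $v$, the individual waves of $w$, and their conjugates. For each monomial, let $\nu_{k,j}$ be the number of occurrences of the wave $(k,j)$ minus the number of occurrences of its conjugate. There are three cases.

- If $\nu=0$, the phases of the waves cancel. These monomials add up to
$$
F_\phi(t,v)=\lambda\sum_{j=0}^pg_j\,\theta_\tau^{2j}\,|v|^{2(p-j)}v,
$$
where the $g_j$ are polynomials in the $|z_k|^2$, independent of $Q$, with $|g_j|\le CZ^{2j}$.

- Suppose $\nu\ne0$ and $(\nu_{k,j})_j\in\mathbb Z\iota$ for all $k$. There are $m$ factors, of which only $p$ are conjugated. So $\nu$ equals $\iota$ for one $k$ and vanishes for the others. For each $k$ there are $(p+1)!\,p!$ such monomials, and by Lemma 3.1(i) each equals $\lambda\theta_\tau^m|z_k|^{2p}z_kE_k$.

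- All other monomials fall under Lemma 3.1(ii). Call their sum $\mathcal R$.

Therefore

$$
F(v+w)=F_\phi(t,v)+\frac i\tau\theta_\tau^mS(t)\phi+\mathcal R. \tag{3.3}
$$

*Step 2: The low frequencies.* Consider the equation

$$
v=S(t)\Pi u_0+\mathcal D\Big(\Pi F_\phi(t,v)+\frac i\tau\theta_\tau^mS(t)\phi\Big). \tag{3.4}
$$

On the ball of radius $5R$ in $H^\sigma$, the map $F_\phi(t,\cdot)$ is $CZ^{2p}$-Lipschitz and vanishes at $0$. For $c_1$ small, (3.4) thus has a unique solution $v_\phi$ with values in this ball. It depends continuously on $\phi$, and $\|F_\phi(t,v_\phi)\|_{L^1H^\sigma}\le R$. The continuous map

$$
\phi\mapsto\Pi\big(S(-\tau)u_1-u_0\big)-S(-\tau)\,\mathcal D\big(\Pi F_\phi(t,v_\phi)\big)(\tau)
$$

preserves the finite-dimensional ball $\{\phi=\Pi\phi,\ \|\phi\|_{H^\sigma}\le3R\}$. By Brouwer's theorem it has a fixed point, which we use from now on. Then $v=v_\phi$ satisfies $v(\tau)=\Pi u_1$. Writing $v=\sum_{|l|\le\Lambda}v_l(t)E_l$, we also get $\sum\|v_l\|_*\le CR$ from (3.4).

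*Step 3: The control.* Expanding $v$ in $\mathcal R$ gives a finite sum

$$
\mathcal R=\sum_\alpha c_\alpha(t)e^{-i\Omega_\alpha t}E_{l_\alpha},\qquad\sum_\alpha\|c_\alpha\|_*\le CZ^m .
$$

Here $l_\alpha=Q\sum\nu_{k,j}q_{k,j}+l'$ with $|l'|\le m\Lambda$. By Lemma 3.1(ii), $|l_\alpha\cdot n|\ge Q-m\Lambda H\ge K$ for $0<|n|\le H$. Thus $l_\alpha\in\mathcal G(H,K)$. The frequencies of $w$ lie in $\mathcal G(H,K)$ for the same reason.

Write $\mathcal R=\mathcal R'+\mathcal R''$, where $\mathcal R'$ contains the terms with $|\Omega_\alpha|\le K/2$. Set

$$
g=(i\partial_t+\Delta)w-\mathcal R',\qquad h=\chi g .
$$

The function $g$ is a sum of terms $c(t)e^{-i\Omega t}E_l$ to which Lemma 2.3 applies, with

$$
\sum\|c\|_*\le C(Z/\tau+Z^m)\le CZ/\tau .
$$

With (2.4), this proves the bound on $h$ in (3.1).

*Step 4: The error.* By (3.3) and (3.4), the function $U=v+w$ satisfies $U(\tau)=\Pi u_1$ and

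$$
U=S(t)u_0+\mathcal D(F(U)+h)-\rho,
$$

$$
\rho=S(t)(1-\Pi)u_0+\mathcal D\big((1-\Pi)F_\phi(t,v)+\mathcal R''+(\chi-1)g\big).
$$

We have $\|(1-\Pi)f\|_{\mathcal A}\le C\Lambda^{-1}\|f\|_{H^\sigma}$. Using (2.5) for $\mathcal R''$ and Lemma 2.3 for $g$, we obtain

$$
\|\rho\|_{L^\infty\mathcal A}+\|(1-\Pi)u_1\|_{\mathcal A}\le CZ\Big(\frac1\Lambda+\frac{r^{-d}}{K\tau}+\frac{r^{-d-1}}H\Big).
$$

This is at most $\eta/2$ for suitable $\Lambda,H,Q$ bounded by a fixed power of $2/(\tau\eta r)$.

Since $\|U\|_{L^\infty\mathcal A}\le CZ$, Lemma 2.1 applies with $y=\rho$ if $c_1$ is small. It gives a solution $u$ of (1.1) with $\|u-U\|_{L^\infty\mathcal A}\le2\|\rho\|_{L^\infty\mathcal A}$, and (3.1) follows. Finally, $g$ is a trigonometric polynomial of degree at most $CQ(\Lambda H)^C$. Hence (3.2) follows from (2.4) and (2.2). ∎

## 4. Controllability of the linearized equation

Fix $s>s_*$, $R>0$ and $r\le1$. We use two large integers, chosen in the order $N_0$, $N_1$ and depending only on $d,p,s$. Set

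$$
H=\lceil2+R+1/r\rceil^{N_0},\qquad\varepsilon=H^{-3d^2},\qquad0<T\le H^{-N_1},\qquad K=\lceil T^{-2}\rceil, \tag{4.1}
$$

and write $\mathcal G=\mathcal G(H,K)$. Constants $C$ are independent of $N_0$ and $N_1$. Any quantity $H^CT^c$ with $c>0$ is thus small when $N_1$ is large.

### 4.1. A partition of the remaining frequencies

**Lemma 4.1.** *There is a partition of $\mathbb Z^d\setminus\mathcal G$ into sets $\mathcal K_1,\dots,\mathcal K_J$, with $J\le CH^{d^2}$, and there are vectors $q_j,k_j\in\mathbb Z^d$ with $0<|q_j|\le H^CK$ and $|k_j|=K^2$, such that every $k\in\mathcal K_j$ satisfies*

$$
k\cdot k_j\le0,\qquad|k\cdot q_j|\le H^CK^2,\qquad k+aq_j\in\mathcal G\ \text{ for all integers }0<|a|\le p+1 .
$$

*Proof.* Call $n\in\mathbb Z^d$ *short* if $0<|n|\le H$. Let $K_i=KL^i$, where $L=C'H^{2d+2}$ and $C'$ is a large integer. For $k\notin\mathcal G$, let $V_i(k)$ be the real span of the short vectors $n$ with $|k\cdot n|<K_i$. These spaces increase and $V_0(k)\ne\{0\}$. So there is a least $i\le d-1$ with $V_i(k)=V_{i+1}(k)=:V$.

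Classify $k$ by $i$, by $V$, and by whether its first coordinate is positive. There are at most $CH^{d^2}$ classes. For each class, take $k_j=\pm(K^2,0,\dots,0)$ with the sign for which $k\cdot k_j\le0$.

The space $V$ has a basis of short vectors $n$ with $|k\cdot n|<K_i$, and its Gram determinant is at least $1$. Cramer's rule gives

$$
|k\cdot x|\le dH^{d-1}K_i|x|\qquad(x\in V). \tag{4.2}
$$

Choose $b\in V\cap\mathbb Z^d$, depending only on $V$, with $|b|\le CH^{d+1}$ and $b\cdot n\ne0$ for all short $n\in V$. This is possible because, in a basis of short vectors, we must avoid the zeros of at most $CH^d$ nonzero linear forms. Put $q_j=2dH^dK_ib$. The bounds on $|q_j|$ and $|k\cdot q_j|$ follow, the second by (4.2).

Let $n$ be short and $0<|a|\le p+1$. If $n\in V$, then (4.2) gives

$$
|(k+aq_j)\cdot n|\ge2dH^dK_i-dH^dK_i\ge K .
$$

If $n\notin V$, then $|k\cdot n|\ge LK_i$ and $|aq_j\cdot n|\le CH^{2d+2}K_i$. So again $|(k+aq_j)\cdot n|\ge K$ when $C'$ is large. ∎

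### 4.2. The reference trajectory

Divide $[0,T]$ into $3J+1$ consecutive intervals of length $\tau=T/(3J+1)$, named

$$
I_1^+,\ I_1^0,\ I_1^-,\ \dots,\ I_J^+,\ I_J^0,\ I_J^-,\ I_* .
$$

Let $t_j$ be the midpoint of $I_j^0$, and set

$$
\mu=K^{-7/2},\qquad A=(\varepsilon/\mu)^{1/(2p)}\in[1,K^{7/4}].
$$

Define the *pulses*

$$
U(t)=A\,S(t-t_j)\big(e_{k_j}+e_{k_j+q_j}\big)\qquad\text{for }t\in[t_j,t_j+\mu],
$$

and let $U(t)=0$ at all other times. The differential of $F$ is the real-linear operator

$$
F'(U)y=\lambda\big((p+1)|U|^{2p}y+p\,U^{p+1}\overline U^{\,p-1}\,\overline y\big).
$$

**Lemma 4.2.** *There are $N=N(d,p,s)\ge2s$, a control $h_\sharp$, and piecewise continuous functions $u_\sharp$ and $\rho$, such that*

$$
u_\sharp=\mathcal D(F(u_\sharp)+h_\sharp)-\rho,\qquad u_\sharp=0\text{ on }I_*,\qquad\|u_\sharp\|_{L^\infty H^s}+\|h_\sharp\|_{L^\infty H^s}\le K^N .
$$

*The function $\rho$ is continuous on $I_*$. With $\delta=K^{-N-1}$ in the definition of $\mathcal B$, $X$ and $Y$, we have*

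$$
\|\rho\|_Y\le1,\qquad\int_0^T\|u_\sharp\|_{\mathcal B}^{2p}\,dt\le CJ\varepsilon,\qquad\int_0^T\|F'(u_\sharp)-F'(U)\|_{X\to X}\,dt\le CJ\varepsilon^2. \tag{4.3}
$$

*Proof.* Let $\sigma=s+dm$. On $[t_j,t_j+\mu]$, let $W_j$ be the uncontrolled solution with $W_j(t_j)=U(t_j)$. Since $\mu A^{2p}=\varepsilon$, Lemma 2.1 and (2.2) give

$$
\|W_j-U\|_{\mathcal A}\le C\varepsilon A,\qquad\|W_j\|_{H^\sigma}\le CAK^{2\sigma}\le R':=K^{2\sigma+2}.
$$

Apply Proposition 3.2 with size $R'$, time $\tau'=K^{-m}R'^{-2p}$ and accuracy $1/K$. Note that $\tau'Z^{2p}=1/K$ and $\tau'+\mu\le\tau/2$. We define $u_\sharp$ as follows.

- On $[t_j-\tau',t_j)$, it is a controlled solution starting from $0$ and ending within $1/K$ of $W_j(t_j)$ in $\mathcal A$.
- On $[t_j,t_j+\mu]$, it equals $W_j$.
- On $[t_j+\mu,t_j+\mu+\tau')$, it is a controlled solution starting from $W_j(t_j+\mu)$ and ending within $1/K$ of $0$.
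- Elsewhere it is $0$.

Let $h_\sharp$ be the corresponding control. The Duhamel formula holds with $-\rho$ equal to the sum of the free waves issued from the at most $2J$ jumps of $u_\sharp$, each starting at the time of its jump.

By (3.2) and $1/r\le K$, the $H^\sigma$ norms of $u_\sharp$, $h_\sharp$, $U$ and the jumps are bounded by a fixed power of $K$. This fixes $N$. For each of these functions,

$$
\|\cdot\|_{\mathcal B}\le\|\cdot\|_{\mathcal A}+C\delta\|\cdot\|_{H^\sigma}\le\|\cdot\|_{\mathcal A}+C/K .
$$

In particular $\|\rho\|_Y\le CJ/K\le1$. On each interval of length $\tau'$, (3.1) gives $\int\|u_\sharp\|_{\mathcal B}^{2p}\le C/K\le\varepsilon^2$. On each pulse, $\|U\|_{\mathcal B}\le CA$ and $\|u_\sharp-U\|_{\mathcal B}\le C\varepsilon A$. These bounds and Lemma 2.2(b) prove (4.3). ∎

We keep this value of $\delta$. Multiplication by $e_n$ is then bounded on $X$, uniformly for $|n|\le CK^2$.

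### 4.3. From the pulses to exact controllability

**Proposition 4.3.** *There is a real-linear map $y_1\mapsto\mathcal Hy_1$ from $X$ to controls, with*

$$
\|\mathcal Hy_1\|_{L^\infty X}\le H^CT^{-1}\|y_1\|_X,
$$

*such that the solution of $y=\mathcal D(F'(u_\sharp)y+\mathcal Hy_1)$ satisfies $y(T)=y_1$.*

*Proof.* All unmarked norms and error terms are taken in $X$. Let $\Pi_j$ and $\Pi_{\mathcal G}$ be the projections on the frequencies in $\mathcal K_j$ and $\mathcal G$. Given $f\in X$, we build a control whose effect at time $T$ is close to $S(T)f$.

*Step 1: Definition of the control.* Let $I$ be one of the $3J+1$ intervals, and let $y$ have spectrum in $\mathcal G$. Set $\mathcal C_Iy=\frac i\tau\mathbf 1_I(t)\chi S(t)y$. Apply Lemma 2.3 on $I$ with $M=6d^2+1$. For $N_0$ and then $N_1$ large, it gives

$$
S(-t)\mathcal D(\mathcal C_Iy)(t)=\frac{|I\cap[0,t]|}\tau\,y+O(\varepsilon^2\|y\|). \tag{4.4}
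$$

Let $\beta_a=(p+1)\binom{2p}{p+a}$ for $|a|\le p$, and let $\mathcal T_j=S(-t_j)\,e_{q_j}S(t_j)$. The operator $\mathcal T_j$ shifts frequencies by $q_j$. Define

$$
\xi_j=\frac{i\lambda}{\beta_{-1}\varepsilon}\,\mathcal T_j\Pi_jf,\qquad g_j=\sum_{|a|\le p,\ a\ne-1}\frac{\beta_a}{\beta_{-1}}\,\mathcal T_j^{\,a+1}\Pi_jf .
$$

By Lemma 4.1, both have spectrum in $\mathcal G$. Moreover $\|\xi_j\|\le C\varepsilon^{-1}\|f\|$ and $\|g_j\|\le C\|f\|$. The control is

$$
\mathcal Cf=\sum_{j=1}^J\big(\mathcal C_{I_j^+}\xi_j-\mathcal C_{I_j^-}\xi_j\big)+\mathcal C_{I_*}\Big(\Pi_{\mathcal G}f-\sum_jg_j\Big).
$$

It emits the fast wave $\xi_j$ before the $j$-th pulse and absorbs it afterwards. By (2.4), $\|\mathcal Cf\|_{L^\infty X}\le H^CT^{-1}\|f\|$.

By (4.4), the function $y^0=\mathcal D\mathcal Cf$ satisfies $\|y^0\|_{L^\infty X}\le C\varepsilon^{-1}\|f\|$ and

$$
y^0(t)=S(t)\xi_j+O(J\varepsilon\|f\|)\qquad(t\in I_j^0), \tag{4.5}
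$$

$$
S(-T)y^0(T)=\Pi_{\mathcal G}f-\sum_jg_j+O(J\varepsilon\|f\|). \tag{4.6}
$$

*Step 2: The effect of one pulse.* We claim that

$$
-i\int_{t_j}^{t_j+\mu}S(-t)F'(U)S(t)\xi_j\,dt=\Pi_jf+g_j+O\big(H^CK^{-1/2}\|f\|\big). \tag{4.7}
$$

By translation in time we may take $t_j=0$. Write $q=q_j$ and

$$
\zeta=\exp\big(iq\cdot x-it(2k_j\cdot q+|q|^2)\big),
$$

so that $U=AE_{k_j}(1+\zeta)$. Then

$$
(p+1)|U|^{2p}=A^{2p}\sum_{|a|\le p}\beta_a\zeta^a,\qquad U^{p+1}\overline U^{\,p-1}=A^{2p}E_{k_j}^2\,\zeta^{1-p}(1+\zeta)^{2p}.
$$

Every frequency of $\xi_j$ has the form $l=k+q$ with $k\in\mathcal K_j$.

For the first term of $F'(U)$, we have $S(-t)(\zeta^aE_l)=e^{it\Omega}e_{l+aq}$, where

$$
\Omega=2a(l-k_j)\cdot q+(a^2-a)|q|^2,\qquad|\Omega|\le H^CK^3 .
$$

The mean of $e^{it\Omega}$ over $[0,\mu]$ is therefore $1+O(H^CK^{-1/2})$.

For the second term and $|a|\le p+1$, we have $S(-t)(E_{k_j}^2\zeta^a\overline{E_l})=e^{it\Omega'}e_{2k_j+aq-l}$, where

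$$
\Omega'=|l-k_j|^2+|l-k_j-aq|^2-a|q|^2 .
$$

Since $k\cdot k_j\le0$, we have $|k-k_j|\ge K^2$, and hence $\Omega'\ge K^4/2$. The mean of $e^{it\Omega'}$ over $[0,\mu]$ is thus $O(K^{-1/2})$.

Both estimates are uniform in $k\in\mathcal K_j$, so Lemma 2.2(b) applies. As $\mu A^{2p}=\varepsilon$, the left side of (4.7) equals

$$
-i\lambda\varepsilon\sum_{|a|\le p}\beta_a\mathcal T_j^{\,a}\xi_j+O\big(H^CK^{-1/2}\|f\|\big).
$$

The term $a=-1$ is $\Pi_jf$, and the other terms add up to $g_j$. This proves (4.7).

*Step 3: Conclusion.* Let $y$ solve $y=y^0+\mathcal D(F'(u_\sharp)y)$. By (4.3), $\|y-y^0\|_{L^\infty X}\le CJ\varepsilon\|y^0\|_{L^\infty X}$, and then

$$
\big\|y-y^0-\mathcal D(F'(U)y^0)\big\|_{L^\infty X}\le CJ^2\varepsilon^2\|y^0\|_{L^\infty X}\le CJ^2\varepsilon\|f\| .
$$

We combine this with (4.5), (4.6) and (4.7). The $g_j$ cancel, and $\Pi_{\mathcal G}f+\sum_j\Pi_jf=f$. Hence

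$$
\|S(-T)y(T)-f\|\le C\big(J^2\varepsilon+JH^CK^{-1/2}\big)\|f\|\le\tfrac12\|f\|,
$$

because $J^2\varepsilon\le CH^{-d^2}$ and $K^{-1/2}\le T$. The real-linear map $f\mapsto y(T)$ is therefore invertible on $X$, with inverse of norm at most $2$. We take $\mathcal H$ to be $\mathcal C$ composed with this inverse. ∎

## 5. Proof of the main results

### 5.1. Exact controllability at polynomial cost

*Proof of Theorem 1.1.* Assume first that $T\le H^{-N_1}$, as in (4.1). Put

$$
\mathcal Q(v)=F(u_\sharp+v)-F(u_\sharp)-F'(u_\sharp)v .
$$

By Lemma 2.2 and (4.3), the operator $y\mapsto\mathcal D(F'(u_\sharp)y)$ has norm at most $CJ\varepsilon\le\frac12$ on $Y$. For $v\in Y$, define successively $y_v$, $h_v$ and $\tilde y_v$ by

$$
y_v=S(t)u_0+\rho+\mathcal D\big(F'(u_\sharp)y_v+\mathcal Q(v)\big),
$$

$$
h_v=\mathcal H\big(u_1-y_v(T)\big),\qquad\tilde y_v=\mathcal D\big(F'(u_\sharp)\tilde y_v+h_v\big).
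$$

The value $y_v(T)$ is well defined because $y_v$ is continuous on $I_*$. Let $\Phi(v)=y_v+\tilde y_v$. Then $\Phi(v)(T)=u_1$.

By Proposition 4.3, $\|\mathcal Hy_1\|_{L^1X}\le H^C\|y_1\|_X$, a bound that does not depend on $T$. So for some constant $C_1$,

$$
\|\Phi(0)\|_Y\le H^{C_1},\qquad\|\Phi(v)-\Phi(v')\|_Y\le H^{C_1}\|\mathcal Q(v)-\mathcal Q(v')\|_{L^1X}.
$$

Each monomial of $\mathcal Q(v)$ contains at least two factors $v$ or $\bar v$. On the ball of radius $2H^{C_1}$ in $Y$, Lemma 2.2(d) and (4.3) therefore give

$$
\|\mathcal Q(v)-\mathcal Q(v')\|_{L^1X}\le H^CT^\vartheta\|v-v'\|_Y .
$$

For $N_1$ large, $\Phi$ is a contraction of this ball. Let $v$ be its fixed point, and set $u=u_\sharp+v$ and $h=h_\sharp+h_v$. The terms $\rho$ cancel, so

$$
u=S(t)u_0+\mathcal D(F(u)+h),\qquad u(T)=u_1 .
$$

We have $u\in L^\infty H^s\cap L^\gamma L^\infty$. Hence $F(u)\in L^1H^s$, and $u$ is continuous in $H^s$. By Lemma 2.2(a), Lemma 4.2 and Proposition 4.3,

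$$
\|u\|_{L^\infty H^s}+\|h\|_{L^\infty H^s}\le K^N+\delta^{-1}H^CT^{-1}\le T^{-N'}
$$

for some $N'=N'(d,p,s)$.

For general $T$, let $T'=\min(T/2,H^{-N_1})$. Steer $u_0$ to $0$ on $[0,T']$, remain at $0$, and steer $0$ to $u_1$ on $[T-T',T]$. The resulting bound $T'^{-N'}$ has the stated form. ∎

### 5.2. The exact order of the cost

In the rest of the paper, constants may depend on $\omega$. We need a local result in which smallness is required only in $\mathcal A$.

**Lemma 5.1.** *Let $\sigma>d/2$ and $\tau>0$. There are $\eta_\tau,C_\tau>0$ such that every $u_0\in H^\sigma$ with $\|u_0\|_{\mathcal A}\le\eta_\tau$ is steered to $0$ in time $\tau$ by a control $h\in L^\infty H^\sigma$ with*

$$
\|h\|_{L^\infty\mathcal A}+\|u\|_{L^\infty\mathcal A}\le C_\tau\|u_0\|_{\mathcal A}.
$$

*Proof.* Let $\Gamma=\int_0^\tau S(-t)\chi S(t)\,dt$. For every nonempty open set $\omega'$, one has

$$
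\|f\|_{L^2}^2\le C\int_0^\tau\|S(t)f\|_{L^2(\omega')}^2dt,
$$

see [AM14, Theorem 4]. Hence $\Gamma$ is invertible on $L^2$. Its matrix in the basis $(e_k)$ satisfies $|\Gamma_{kl}|\le\tau|\hat\chi(k-l)|$.

Jaffard's theorem [Jaf90b] states that if an invertible operator on $\ell^2(\mathbb Z^d)$ has entries $O(\langle k-l\rangle^{-M})$ with $M>d$, then so does its inverse. Thus $\Gamma^{-1}$ is bounded on $\mathcal A$ and on $H^\sigma$.

Use the norm $\|\cdot\|_{\mathcal A}+\delta'\|\cdot\|_{H^\sigma}$, with $\delta'>0$ so small that $u_0$ has norm at most $2\|u_0\|_{\mathcal A}$. By (2.1), products are bounded for this norm uniformly in $\delta'$, and so is $\Gamma^{-1}$. Define

$$
h_u=-i\chi S(t)\Gamma^{-1}\big(u_0+S(-\tau)\mathcal DF(u)(\tau)\big).
$$

The map $u\mapsto S(t)u_0+\mathcal D(F(u)+h_u)$ takes values that vanish at $t=\tau$. If $\eta_\tau$ is small, it is a contraction of a ball of radius $C_\tau\|u_0\|_{\mathcal A}$. Its fixed point is the required solution. ∎

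*Proof of Theorem 1.2.* (i) The equation is invariant under $(u,h)(t)\mapsto(\bar u,\bar h)(T-t)$. So it suffices to steer $u_0$ to $0$ in time at most $T/2$. Take $\tau=\min(T/4,c_1R^{-2p})$. Then

$$
Z=(R/\tau)^{1/m}\le C\big(R+(R/T)^{1/m}\big).
$$

Apply Proposition 3.2 with target $0$, and then Lemma 5.1 on an interval of length $T/4$. The bounds on $u$ and $h$ in (3.1) do not depend on $\eta$. We may therefore choose $\eta\le\eta_{T/4}$ so small that $C_{T/4}\,\eta\le Z$. This gives

$$
\|h\|_{L^1\mathcal A}+\|u\|_{L^\infty\mathcal A}\le CZ,\qquad\|h\|_{L^\infty\mathcal A}\le CZ/\tau .
$$

If $TR^{2p}\le1$, then $\tau\ge cT$, which gives the last assertion.

(ii) Choose $\psi\in C_c^\infty(\mathbb T^d\setminus\overline\omega)$ with $\langle\phi,\psi\rangle\ne0$, and let $M=\|u\|_{L^\infty((0,T)\times\mathbb T^d)}$. Testing the equation against $\psi$ gives

$$
R\le CT(M+M^m).
$$

Since $R/T\ge1$, we get $M\ge c(R/T)^{1/m}$. Also $M\ge R\|\phi\|_{L^\infty}$. This proves the bound on $u$.

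The mass identity gives $\|h\|_{L^1L^2}\ge R\|\phi\|_{L^2}$. Hence $B:=R\|\phi\|_{\mathcal A}+\|h\|_{L^1\mathcal A}$ satisfies

$$
cR\le B\le C\|h\|_{L^1\mathcal A}.
$$

If $TB^{2p}\le c_0$, then Lemma 2.1 with $U=0$ gives $M\le2B$. Otherwise $B^m\ge c_0B/T\ge cR/T$. In both cases $B\ge c(R/T)^{1/m}$, which proves the bound on $h$. ∎

### 5.3. The integrable case

*Proof of Theorem 1.3.* Choose a compact interval $I=[x_1,x_2]$ disjoint from $\overline\omega$, and a compact interval $I_0\subset(x_1,x_2)$ on which $\phi\not\equiv0$. On $[0,T]\times I$, the function $w=u/\sqrt2$ is a classical solution of $iw_t+w_{xx}=2\lambda|w|^2w$. This equation is the compatibility condition of the two systems

$$
a_x=wb,\qquad b_x=\lambda\bar wa, \tag{5.1}
$$

$$
a_t=i(w_xb-\lambda|w|^2a),\qquad b_t=i\lambda(|w|^2b-\bar w_xa). \tag{5.2}
$$

For each $x\in I$, solve (5.2) backwards from $(a,b)=(0,1)$ at $t=T$. The pair $(a_x-wb,\ b_x-\lambda\bar wa)$ also solves (5.2), and it vanishes at $t=T$ because $w(T)=0$. So (5.1) holds on $[0,T]\times I$. A direct computation gives

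$$
|b|^2-\lambda|a|^2=1,\qquad\partial_t|a|^2+2\partial_x\operatorname{Im}(w\bar ab)=0 .
$$

The flux is bounded by $2\|w(t)\|_{L^\infty}(1+|a|^2)$.

Let $\ell(t)=2\int_t^T\|w\|_{L^\infty}dt'$, and suppose that $\ell(0)<\operatorname{dist}(I_0,\partial I)$. By the bound on the flux, the function

$$
t\mapsto\int_{x_1+\ell(t)}^{x_2-\ell(t)}(1+|a|^2)\,dx
$$

is nondecreasing. It equals $x_2-x_1$ at $t=T$. Hence

$$
\int_{I_0}|a(0,x)|^2dx\le2\ell(0).
$$

Now consider the two-dimensional space of solutions of (5.1) with $w=\phi/\sqrt2$. On this space, the form $\int_{I_0}|a|^2$ is positive definite. Indeed, if $a=0$ on $I_0$, then $b$ is constant there and $\phi b=0$, so $b=0$. Our solution satisfies $|a|^2+|b|^2\ge1$, so $\int_{I_0}|a(0,x)|^2dx\ge c$ with $c$ independent of $T$ and $h$.

In all cases, then, $\ell(0)\ge c$. This gives $\|u\|_{L^\infty((0,T)\times\mathbb T)}\ge c/T$.

Finally, let $B=\|\phi\|_{\mathcal A}+\|h\|_{L^1\mathcal A}$. As in Section 5.2, $B\le C\|h\|_{L^1\mathcal A}$. Either $TB^2>c_0$, or Lemma 2.1 gives $2B\ge\|u\|_{L^\infty}\ge c/T$. In both cases $B\ge cT^{-1/2}$. ∎
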